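\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\A}{{\mathscr A}}
\newcommand{\B}{{\mathscr B}}
\newcommand{\E}{{\mathscr E}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\Z}{{\mathscr Z}}
\newcommand{\Harm}{{\mathbf H}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\bs}{\bar{\sigma}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\td}{{\rm td}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
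\newcommand{\SheafEnd}{{\mathscr E}nd}

\begin{document}
\title[Stability conditions on generic hyperk\"ahler manifolds]
{Bridgeland stability conditions exist on generic hyperk\"ahler manifolds of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Mumford--Tate generic K\"ahler deformation of the Hilbert scheme of $n\geq 2$ points on a $K3$ surface. Such a manifold has no non-trivial line bundles. We prove that $X$ carries numerical Bridgeland stability conditions with full support, and that $-\int_X e^{-i\omega}\ch$ is the central charge of a stability condition for every K\"ahler class $\omega$. The heart consists of the perverse coherent sheaves of middle perversity. The proof combines a Hodge theorem for hyperholomorphic bundles with isolated singularities with a Fourier--Mukai kernel transported to $X$ along a twistor path.
\end{abstract}

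\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability conditions on compact K\"ahler manifolds}
Let $X$ be a compact K\"ahler manifold. Denote by $D(X)$ the derived category of complexes of $\OO_X$-modules with bounded coherent cohomology. Let $N(X)$ be the quotient of its Grothendieck group by the radical of the Euler form. It is a lattice of finite rank.

\begin{defi}
Let $\Gamma$ be a quotient lattice of $N(X)$, with a norm on $\Gamma_\RR$. A {\em numerical stability condition} with respect to $\Gamma$ consists of the heart $\B$ of a bounded $t$-structure on $D(X)$ and a homomorphism $Z:\Gamma\rightarrow\CC$ with the following properties.
\begin{enumerate}
\item $Z$ maps the non-zero objects of $\B$ to $\RR_{>0}\cdot e^{i\pi(0,1]}$, and Harder--Narasimhan filtrations exist in $\B$ \cite[Prop. 5.3]{bridgeland}.
\item There is a constant $c>0$, such that $|Z(E)|\geq c\|E\|$ for all semistable $E$.
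\end{enumerate}
The stability condition has {\em full support} if $\Gamma=N(X)$.
\end{defi}

A K\"ahler class $\omega$ and a class $B\in H^{1,1}(X,\RR)$ determine the {\em large volume central charge}
\[
Z_{B,\omega}(E):=-\int_X e^{-B-i\omega}\ch(E).
\]
It is expected to underlie a stability condition when $\omega$ is large; see \cite{bridgeland-K3,BMT} for the projective case.

Chunyi Li proved that every smooth complex projective variety carries a numerical stability condition \cite{chunyi-li} (see also \cite{LLL}), and Zhirui Li obtained full support \cite{zhirui-li}. These results do not apply to manifolds without ample line bundles. For such manifolds, the closest earlier results are those of Huybrechts, Macr\`i, and Stellari on generic $K3$ surfaces \cite{HMS} and of Meinhardt on generic complex tori \cite{meinhardt}. In both cases the Chern character of a sheaf has only two components. We know of no earlier construction on a non-projective irreducible holomorphic symplectic manifold of dimension greater than two. There the Chern character has components in the intermediate degrees, and stable reflexive sheaves need not be locally free.

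\subsection{Generic manifolds of $K3^{[n]}$-type}
Fix $n\geq 2$. Let $X$ be of {\em $K3^{[n]}$-type}, that is, a compact K\"ahler deformation of the Hilbert scheme of $n$ points on a $K3$ surface. Denote by $q$ the Beauville--Bogomolov--Fujiki form on $H^2(X,\QQ)$.

\begin{defi}
$X$ is {\em generic}, if no proper algebraic subgroup of $SO(q)$ defined over $\QQ$ contains the circle defining the Hodge structure of $H^2(X,\QQ)$.
\end{defi}

The non-generic manifolds form a countable union of proper analytic subsets of the marked moduli space. Our main result, in short form, is the following.

\begin{thm}
\label{thm-short}
Every generic manifold of $K3^{[n]}$-type carries numerical stability conditions with full support. Furthermore, $Z_{0,\omega}$ is the central charge of a numerical stability condition, for every K\"ahler class $\omega$.
\end{thm}

Assume that $X$ is generic. Given $K\in D(X)$ and $x\in X$, let $K(x)$ be the derived fiber of $K$ at $x$ and let $K^\vee$ be the derived dual.

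\begin{defi}
$\A(X)\subset D(X)$ is the full subcategory of objects $P$, such that the cohomology of $P(x)$ lies in degrees $[-n,n]$ for all $x$, and in degree $0$ for all but finitely many $x$.
\end{defi}

$\A(X)$ contains all vector bundles and the objects $\OO_x[-n]$. The class $\ch(K)$ is $\mathfrak{so}(q)$-invariant (Lemma \ref{lemma-generic}), and so $\lambda\mapsto\int_Xe^\lambda\ch(K)$ is a polynomial in $q(\lambda)$. Define rational numbers $d_0(K),\dots,d_n(K)$ by
\begin{equation}
\label{eq-d}
(-1)^n\int_X e^{\lambda}\ch(K)=\sum_{j=0}^n d_j(K)\,(-q(\lambda))^j,
\qquad \lambda\in H^2(X,\CC).
\end{equation}
Then $d_{n-k}(K)$ is a positive multiple of $(-1)^k\int_X\ch_{2k}(K)\omega^{2n-2k}$.

\begin{thm}
\label{thm-positivity}
$\A(X)$ is the heart of a bounded $t$-structure and has finite length. Every non-zero object $P$ of $\A(X)$ satisfies $d_j(P)\geq 0$, for $0\leq j\leq n$, and at least one of these inequalities is strict.
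\end{thm}

Let $\Gamma\subset\QQ^{n+1}$ be the image of $(d_0,\dots,d_n)$. It is a quotient of $N(X)$, by Lemma \ref{lemma-numerical}. We can now state Theorem \ref{thm-short} in detail.

\begin{thm}
\label{thm-main}
Let $\omega$ be a K\"ahler class and let $B\in H^{1,1}(X,\RR)$. Set $z:=-q(B+i\omega)$. Assume that $z\neq 0$ and $|\arg z|<\pi/n$.
\begin{enumerate}
\item
\label{item-large-volume}
There exists a stability condition with respect to $\Gamma$ with central charge $Z_{B,\omega}$. The skyscraper sheaves are stable of phase $1$, and every slope-stable vector bundle is stable. If $n=2$, then this stability condition has full support.
\item
\label{item-full-support}
There exists a class $\gamma\in H^*(X,\QQ)$, depending only on $X$, such that $-\int_X(e^{-B-i\omega}+\epsilon\gamma)\ch$ is the central charge of a stability condition with full support, for every $\epsilon>0$.
\end{enumerate}
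\end{thm}

The hypothesis on $z$ holds for all $\omega$ if $B=0$. For arbitrary $B$ it holds once $\omega$ is replaced by a large multiple. We do not treat non-projective manifolds that are not generic, and for $n\geq 3$ we do not claim full support when $\epsilon=0$.

\subsection{Outline of the proof}
In Section \ref{sec-perverse} we show that $\A(X)$ is a heart of finite length. A simple object of positive rank restricts to the complement of a finite set as a hyperholomorphic bundle.

In Section \ref{sec-hodge} we extend Verbitsky's Hodge theory of hyperholomorphic bundles \cite{V-bundles,V-dolbeault} to such punctured manifolds, in degrees less than $n$. We use $L^2$ estimates in the manner of H\"ormander \cite{hormander}, with the weight $e^{-t/r}$, where $r$ is the distance to the punctures, and we let $t$ tend to $0$. No description of the singularities of the connection is needed.

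In Section \ref{sec-vanishing} we use a Fourier--Mukai kernel on $X\times Y$, which Markman obtained by deformation along a twistor path \cite{markman-isometries}. It provides a family of bundles on $X$, for which the class $\bs\in H^2(\OO_X)$ is a sum of products of Kodaira--Spencer classes. The argument of Green and Lazarsfeld \cite{GL} shows that $\bs$ annihilates the cohomology of a general twist. By Section \ref{sec-hodge}, that cohomology is concentrated in degree $n$.

In Section \ref{sec-positivity} we transform an object of $\A(X)$ to a complex on $Y\times Y$, which is generically a vector bundle. The numbers $d_j$ become K\"unneth components of its Chern character, and the Hodge--Riemann relations determine their signs. Theorem \ref{thm-main} is deduced in Section \ref{sec-proof}.

We refer to \cite{BSW} for the Chern character and the Grothendieck--Riemann--Roch Theorem in the analytic category. On a compact K\"ahler manifold, the Chern character in Hodge cohomology agrees with the topological one.

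\section{Perverse coherent sheaves}
\label{sec-perverse}
In this section $X$ is a generic manifold of $K3^{[n]}$-type. We recall the structure of its coherent sheaves and then construct the $t$-structure.

\subsection{Coherent sheaves on a generic manifold}
A hyperk\"ahler metric determines an action of $SU(2)$ on forms and on cohomology. Consider a holomorphic bundle defined away from an analytic subset of codimension at least two. Call a Hermitian metric on it {\em admissible hyperholomorphic}, if its curvature is square integrable and $SU(2)$-invariant. Duals and tensor products inherit this property.

\begin{lem}
\label{lemma-generic}
Choose a hyperk\"ahler metric on $X$ and give $X\times X$ the product metric.
\begin{enumerate}
\item The rational Hodge classes on $X$ and on $X\times X$ are invariant under $\mathfrak{so}(q)$ and under $SU(2)$. In particular, there are none in $H^2(X,\QQ)$ other than $0$.
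\item Proper analytic subsets of $X$ are finite. Those of $X\times X$ have codimension at least $2n$.
\item A reflexive sheaf on $X$ or $X\times X$, with no subsheaf of intermediate rank, carries an admissible hyperholomorphic metric.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $Spin(q)$ acts on $H^*(X,\QQ)$, and its real points contain both the Hodge circle and $SU(2)$ \cite{LL}. The stabilizer of a Hodge class is defined over $\QQ$ and contains the circle.

(2) Subvarieties of a generic manifold are absolutely trianalytic, and a manifold of $K3^{[n]}$-type has no such proper subvarieties of positive dimension, by \cite{V-hilbert} and \cite[Sec. 1.1]{SV}. A proper irreducible subvariety of $X\times X$ is thus either contained in a fiber of the first projection, or generically finite over $X$.

(3) The sheaf is slope-stable and its classes $c_1$ and $c_2$ are $SU(2)$-invariant. Its admissible Einstein--Hermitian metric \cite[Theorem 3]{BS} is therefore hyperholomorphic \cite[Theorem 3.19]{V-sheaves}.
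\end{proof}

\subsection{The middle perversity}
The $t$-structure below is an analytic instance of the perverse coherent $t$-structures of Deligne, Bezrukavnikov, and Kashiwara \cite{AB,kashiwara}. Hearts of this kind appear on generic tori in \cite{meinhardt}. We include the construction, which is short in our setting.

\begin{lem}
\label{lemma-depth}
Let $K$ be a bounded complex with coherent cohomology on a complex manifold of dimension $2n$. If the cohomology of $K(x)$ lies in degrees $\geq a$, then $\Ext^i(\OO_x,K)$ and the local cohomology $H^i_x(K)$ vanish for $i<2n+a$.
\end{lem}

\begin{proof}
Near $x$, the object $K$ is a complex of free modules in degrees $\geq a$. Both groups vanish for $K=\OO$ and $i\neq 2n$.
\end{proof}

Let ${}^pD^{\leq 0}$ consist of the objects $K$, such that $\HH^i(K)$ has finite support for $i>0$ and vanishes for $i>n$. Set ${}^pD^{\geq 0}:=\{K \ : \ K^\vee\in {}^pD^{\leq 0}\}$. The intersection of the two is $\A(X)$, by Nakayama's Lemma.

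\begin{prop}
\label{prop-heart}
The above is a bounded $t$-structure and $\A(X)$ has finite length. Objects of $\A(X)$ have no cohomology sheaves in negative degrees. Those of rank zero are the objects $T[-n]$, where $T$ is a sheaf of finite length.
\end{prop}

\begin{proof}
Let $K\in{}^pD^{\geq 0}$. Then $\Ext^i(\OO_x,K)=0$ for $i<n$, by Lemma \ref{lemma-depth}. If the lowest cohomology sheaf of $K$ has finite support, it thus lies in degree $\geq n$. The last two assertions follow. So does the vanishing of $\Hom(K',K[-1])$ for $K'\in{}^pD^{\leq 0}$, since $K'$ is an iterated extension of the standard truncation $\tau_{\leq 0}K'$ and of objects $\OO_x[-i]$ with $i\leq n$.

Given any $K\in D(X)$, set $M:=(\tau_{\geq 1}K)^\vee$. The sheaves $\HH^i(M)$, $i\geq 0$, have finite support, by Lemma \ref{lemma-generic}. We have the exact triangle
\[
(\tau_{\geq n}M)^\vee\rightarrow \tau_{\geq 1}K\rightarrow(\tau_{\leq n-1}M)^\vee .
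\]
The third term belongs to ${}^pD^{\geq 1}$. The first has finite support and cohomology in degrees $\leq n$. Hence, the fiber of $K\rightarrow(\tau_{\leq n-1}M)^\vee$ belongs to ${}^pD^{\leq 0}$. We get a $t$-structure, which is clearly bounded.

Duality is an anti-equivalence of $\A(X)$, so it remains to show that an ascending chain $P_1\subset P_2\subset\cdots\subset P$ terminates. We may assume that the $P_j$ have the same rank and, dividing by $P_1$, that $P_j=T_j[-n]$. The epimorphism $P^\vee\rightarrow P_j^\vee$ is surjective on $\HH^n$. The length of $T_j$ is thus at most the length of $\HH^n(P^\vee)$.
\end{proof}

\begin{lem}
\label{lemma-simple}
\begin{enumerate}
\item The objects $\OO_x[-n]$ and the slope-stable vector bundles are simple in $\A(X)$.
\item A simple object $P$ of positive rank restricts to the complement of a finite set as a vector bundle, which carries an admissible hyperholomorphic metric for every hyperk\"ahler metric on $X$.
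\end{enumerate}
\end{lem}

\begin{proof}
(1) The first case is clear. All sheaves have degree zero, so a stable bundle $E$ has no subsheaf of intermediate rank. If $P_1\subset E$ in $\A(X)$, then $\HH^0(P_1)$ is a subsheaf of $E$. Hence, $P_1$ or $E/P_1$ has the form $T[-n]$. Now $\Hom(T[-n],E)$ and $\Hom(E,T[-n])$ both vanish.

(2) A subsheaf $F$ of $\HH^0(P)$ belongs to ${}^pD^{\leq 0}$ and maps to $P$. The image of ${}^p\!H^0(F)$ in $P$ has the rank of $F$. Thus $F$ cannot have intermediate rank, and Lemma \ref{lemma-generic}(3) applies to the reflexive hull of $\HH^0(P)$.
\end{proof}

\section{Hodge theory on the complement of a finite set}
\label{sec-hodge}
In this section $X$ is any compact hyperk\"ahler manifold of complex dimension $2n$. Let $\Sigma\subset X$ be a finite set and let $V$ be a holomorphic bundle on $X^\circ:=X\setminus\Sigma$ with an admissible hyperholomorphic metric. Choose holomorphic coordinates $z$ centered at each point of $\Sigma$ and unitary at that point. Let $r$ be a smooth positive function on $X^\circ$, equal to $|z|$ near $\Sigma$.

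\subsection{The quaternionic K\"ahler identities}
The identities (\ref{eq-identities}) and (\ref{eq-bochner}) are due to Verbitsky \cite{V-bundles,V-dolbeault}. We derive them in order to fix the signs. Let $s_{2j-1,2j}=-s_{2j,2j-1}=1$, and let all other $s_{ab}$ be zero. We use local unitary frames $e_1,\dots,e_{2n}$ of $T^{1,0}X$ satisfying $Je_a=s_{ab}\bar{e}_b$, and we sum over repeated indices. Normalize the symplectic form by $\sigma=\sum_j e^{2j-1}\wedge e^{2j}$.

On $V$-valued $(0,*)$-forms, let $\varepsilon^a$ be the product with $\bar{e}^a$ and let $\iota_a$ be its adjoint. Let $L$ be the product with $\bs$ and set $\Lambda:=L^*$. Then $[L,\Lambda]=i-n$ in degree $i$, and $[\Lambda,\varepsilon^a]=s_{ab}\iota_b$. We have
\[
\db=\varepsilon^a\nabla_{\bar{a}},\qquad \db^*=-\iota_a\nabla_a,\qquad
\delta:=s_{ab}\varepsilon^a\nabla_b,\qquad \delta^*=-s_{ab}\iota_a\nabla_{\bar{b}}.
\]
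Consequently,
\begin{equation}
\label{eq-identities}
[L,\db]=[L,\delta]=0,\qquad [\Lambda,\db]=\delta^*,\qquad[\Lambda,\delta]=-\db^*.
\end{equation}
The anticommutator $\{\db,\delta\}$ is $\varepsilon^c\varepsilon^aR(\bar{e}_c,J\bar{e}_a)$, where $R$ is the curvature of $\nabla$. It vanishes, since the $SU(2)$-invariance of $R$ makes $R(\bar{e}_c,J\bar{e}_a)$ symmetric in $a$ and $c$.

Multiply the metric of $V$ by $e^{t\varphi}$, where $\varphi$ is a real function, and mark the resulting norms and operators by the subscript $t$. The operators $\db$ and $\delta^*$ are unchanged, (\ref{eq-identities}) persists, and $\{\db,\delta_t\}=t\theta_\varphi$, where
$
\theta_\varphi:=\db\delta\varphi=s_{ab}\varphi_{b\bar{c}}\,\varepsilon^c\varepsilon^a .
$
Taking the commutator with $\Lambda$, we get for compactly supported $u$
\begin{equation}
\label{eq-bochner}
\|\db u\|_t^2+\|\db_t^*u\|_t^2=\|\delta_tu\|_t^2+\|\delta^*u\|_t^2+t\langle[\theta_\varphi,\Lambda]u,u\rangle_t .
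\end{equation}

\begin{lem}
\label{lemma-weight}
Let $\varphi=-1/r$. There is a constant $C$, such that $[\theta_\varphi,\Lambda]\geq \frac{1}{8}r^{-3}-C$ on forms of degree $i<n$.
\end{lem}

\begin{proof}
Consider first the flat metric and $\varphi=f(|z|^2)$. The group $Sp(n)$ is transitive on spheres, so we may compute at $z=(r,0,\dots,0)$. There $\theta_\varphi=-2f'L-r^2f''\varepsilon^1\varepsilon^2$. Hence,
\[
[\theta_\varphi,\Lambda]=2f'\cdot(n-i)+r^2f''\cdot(1-i_1),
\]
where $i_1\in\{0,1,2\}$ is the degree in $\bar{e}^1,\bar{e}^2$. For $\varphi=-1/r$ this equals $r^{-3}\left(n-i-\frac{3}{4}(1-i_1)\right)\geq\frac{1}{4}r^{-3}$. The metric of $X$ changes the result by $O(r^{-2})$.
\end{proof}

\subsection{A sesquilinear pairing}
Let $w:=e^Le^{-\Lambda}e^L$ be the Weyl element. The following formulas hold in every finite dimensional $\mathfrak{sl}_2$-module. Here $p$ is primitive of weight $-l$, and $b$ is an operator of degree one commuting with $L$.
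\begin{equation}
\label{eq-weyl}
w\frac{L^jp}{j!}=(-1)^j\frac{L^{l-j}p}{(l-j)!},\qquad w^{-1}Lw=-\Lambda,\qquad w^{-1}bw=[\Lambda,b].
\end{equation}
Define the pointwise pairing $Q_0(u,v):=\langle u,w^{-1}v\rangle$. Given an $\SheafEnd(V)$-valued form $\xi=\xi_c\varepsilon^c$, set $\xi':=s_{cd}\xi_c^*\varepsilon^d$. Equation (\ref{eq-weyl}) yields
\begin{equation}
\label{eq-adjoint}
Q_0(\xi u,v)=-Q_0(u,\xi'v),\qquad Q_0(\xi'u,v)=Q_0(u,\xi v).
\end{equation}
It follows that $L$, and $\theta_\psi$ for real $\psi$, are skew with respect to $Q_0$. Furthermore, $\int Q_0(\db u,v)=-\int Q_0(u,\delta v)$, if $u$ or $v$ has compact support in $X^\circ$.

Choose a smooth real function $\psi$ on $X$, which is a K\"ahler potential near $\Sigma$, so that $\psi_{b\bar{c}}$ is the identity matrix there, and such that $d\psi$ vanishes on $\Sigma$. The form
\[
\bs_c:=\bs+\tfrac{1}{2}\db\delta\psi
\]
vanishes near $\Sigma$ and is annihilated by $\db$ and $\delta$. Set
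\[
Q(u,v):=\int_{X^\circ}Q_0(u,\bs_c v)=-\int_{X^\circ}Q_0(\bs_c u,v).
\]
This pairs forms whose degrees add up to $2n-2$, and $Q(v,u)=\pm\overline{Q(u,v)}$, with a sign depending on the degree. If $\delta v=0$, then $Q(\,\cdot\,,v)$ vanishes on $\db$-exact forms.

Let $\Harm=\bigoplus\Harm^i$ be the space of smooth square integrable forms on $X^\circ$ annihilated by $\db$, $\db^*$, $\delta$, and $\delta^*$. It is stable under $L$ and $\Lambda$, by (\ref{eq-identities}) and the adjoint identities.

\begin{lem}
\label{lemma-HR}
Let $p\in\Harm^{n-l}$ be primitive and let $0\leq j<l$. Set
\[
v:=L^jp,\qquad \tilde{v}:=\frac{(-1)^jj!}{(l-1-j)!}L^{l-1-j}p.
\]
Then $Q(u,\tilde{v})=\frac{1}{j+1}\int\langle Lu,Lv\rangle$, for all $u\in\Harm$. Furthermore, $Q(u,\Harm)=0$ if $u\in\Harm$ and $Lu=0$. In particular, for $i<n$, every non-zero $u\in\Harm^i$ pairs non-trivially with $L^{n-1-i}\Harm^i$.
\end{lem}

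\begin{proof}
For elements of $\Harm$ we may replace $\bs_c$ by $\bs$ in the definition of $Q$. Indeed, $(\bs_c-\bs)u=\frac{1}{2}\db(\delta\psi\wedge u)$, and we integrate by parts against a cut-off function $\chi$, with $d\chi$ of size $O(1/\rho)$ and supported where $\rho\leq r\leq 2\rho$. The error tends to zero with $\rho$, since $\delta\psi=O(r)$ and both forms are square integrable. Now $w^{-1}\tilde{v}=-Lv/(j+1)$, by (\ref{eq-weyl}). The last assertion follows from the injectivity of $L$ in degrees less than $n$.
\end{proof}

\subsection{Harmonic representatives}

\begin{lem}
\label{lemma-growth}
If $i<n$, then $H^i(X^\circ,V)$ is finite dimensional, and each class is represented by a smooth form of size $O(r^{-N})$, for some $N$.
\end{lem}

\begin{proof}
$V$ extends to a reflexive sheaf $F$ on $X$, whose local holomorphic sections are locally bounded \cite[Theorem 2]{BS}. Set $K:=(\tau_{\leq n-1}F^\vee)^\vee$. The natural morphism $F\rightarrow K$ is an isomorphism over $X^\circ$. The groups $H^j_\Sigma(K)$ vanish for $j\leq n$, by Lemma \ref{lemma-depth}. Thus $H^i(X,K)\cong H^i(X^\circ,V)$.

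Choose a smooth modification $\beta:\widetilde{X}\rightarrow X$, which is an isomorphism over $X^\circ$, such that $D:=\beta^{-1}(\Sigma)$ is a divisor and $\widetilde{F}:=\beta^*F/{\rm torsion}$ is locally free. Tensoring with $\OO(*D)$ annihilates coherent sheaves supported on $D$. The derived pullback of $K$, tensored with $\OO(*D)$, is therefore isomorphic to $\widetilde{F}(*D)$. As $\widetilde{X}$ is compact, every class in $H^i(X^\circ,V)$ comes from $H^i(\widetilde{X},\widetilde{F}(mD))$, for some $m$. A smooth representative on $\widetilde{X}$ has the required growth, since $\widetilde{F}$ is generated by pullbacks of sections of $F$.
\end{proof}

\begin{thm}
\label{thm-hodge}
The natural map $\Harm^i\rightarrow H^i(X^\circ,V)$ is bijective, for $i<n$.
\end{thm}

\begin{proof}
The map is injective, by Lemma \ref{lemma-HR}. Hence, $\Harm^i$ is finite dimensional and $Q$ pairs it perfectly with $\Harm':=L^{n-1-i}\Harm^i$. If the map is not surjective, then there is a closed non-exact form $u_0$ with $Q(u_0,\Harm')=0$. We may assume that $u_0=O(r^{-N})$, by Lemma \ref{lemma-growth}. We will construct a non-zero $u\in\Harm^i$ with $Q(u,\Harm')=0$, contradicting Lemma \ref{lemma-HR}.

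Step 1: Set $\varphi:=-1/r$ and let $0<t\leq 1$. Then $\|u_0\|_t$ is finite. Project $u_0$ to the orthogonal complement, for the norm $\|\cdot\|_t$, of the forms $\db v$ with $v$ smooth and compactly supported in $X^\circ$. The projection is non-zero. Indeed, $H^i(X^\circ,V)$ is finite dimensional, so Serre duality provides a compactly supported closed form pairing non-trivially with $u_0$. Rescaling the projection, we get a form $u_t$, smooth by elliptic regularity, which satisfies
\[
\|u_t\|_t=1,\qquad \db u_t=\db^*_tu_t=0,\qquad Q(u_t,\Harm')=0.
\]

Step 2: We claim that
\begin{equation}
\label{eq-estimate}
\|\delta_tu_t\|_t^2+\|\delta^*u_t\|^2_t+\frac{t}{16}\|r^{-3/2}u_t\|_t^2\leq Ct .
\end{equation}
Let $\chi:X^\circ\rightarrow[0,1]$ be Lipschitz with compact support. Equation (\ref{eq-bochner}) and Lemma \ref{lemma-weight} yield
\[
\|\delta_t(\chi u_t)\|_t^2+\|\delta^*(\chi u_t)\|^2_t+\frac{t}{8}\|r^{-3/2}\chi u_t\|_t^2\leq Ct+\|\,|\db\chi|\,u_t\|_t^2 .
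\]
Take $\chi=\min\{1,\max\{0,(r-\rho')/\rho\}\}$ and let $\rho'$ tend to $0$. The gradient of $\chi$ stays bounded, so the inequality holds for $\chi_\rho:=\min\{1,r/\rho\}$, and all its terms are finite. Where $r\leq\rho$ we have $r^{-3}\chi_\rho^2\geq\rho^{-3}$. The last term is thus at most a constant times $\rho\|r^{-3/2}\chi_\rho u_t\|_t^2$. For small $\rho$ it is absorbed by half of the third term on the left. Letting $\rho$ tend to $0$, we get (\ref{eq-estimate}).

Step 3: By (\ref{eq-estimate}), the region $r\leq\rho$ contributes at most $16C\rho^3$ to $\|u_t\|_t^2$, uniformly in $t$. Interior elliptic estimates provide a sequence $t\rightarrow 0$, along which $u_t$ converges smoothly on compact subsets of $X^\circ$ to a form $u$. The preceding bound shows that $u\neq 0$. It is square integrable, by Fatou's Lemma. It is annihilated by $\db$ and $\db^*$, and also by $\delta$ and $\delta^*$, by (\ref{eq-estimate}). Finally, $Q(u,\Harm')=0$, since $\bs_c$ has compact support.
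\end{proof}

\begin{cor}
\label{cor-lefschetz}
Multiplication by $\bs_c$ embeds $H^i(X^\circ,V)$ in the compactly supported cohomology $H_c^{i+2}(X^\circ,V)$, for $i<n$.
\end{cor}

\begin{proof}
If $u\in\Harm^i$ and $\bs_cu=\db v$, with $v$ compactly supported, then $Q(u,\Harm)=0$. Hence $u=0$.
\end{proof}

\section{Generic vanishing}
\label{sec-vanishing}
From now on $X$ is again generic of $K3^{[n]}$-type. We construct a family of vector bundles on $X$, whose general member leaves a given object of $\A(X)$ with cohomology in degree $n$ only.

\subsection{Markman's kernel}
Given a vector bundle $U$ of rank $\nu$, set $\kappa(U):=\ch(U)\exp(-c_1(U)/\nu)$. This class depends only on $\PP(U)$ and is defined for twisted bundles as well.

\begin{thm}[{\cite[Theorems 1.5 and 8.4]{markman-isometries}; see also \cite[Sec. 1]{MSYZ}}]
\label{thm-markman}
There exist a manifold $Y$ of $K3^{[n]}$-type, with $H^2(Y,\QQ)$ Hodge isometric to $H^2(X,\QQ)$, and a twisted vector bundle $U$ on $X\times Y$, with the following properties.
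\begin{enumerate}
\item $\PP(U)$ is obtained from $\PP(U_0)$ by deformation along a chain of diagonal twistor lines, where $U_0$ is the locally free kernel of an equivalence between the derived categories of two projective Hilbert schemes. Over each line the deformation is defined by a projective unitary connection with $SU(2)$-invariant curvature.
\item The Hodge class $\kappa(U)\sqrt{\td_{X\times Y}}$ lies in $\bigoplus_jH^j(X)\otimes H^j(Y)$ and induces an isomorphism $H^*(X,\QQ)\rightarrow H^*(Y,\QQ)$.
\end{enumerate}
\end{thm}

$Y$ is generic, and the statement is symmetric in $X$ and $Y$. Let $\nu$ be the rank of $U$. Denote by $U_y$ and $U_x$ the restrictions of $U$ to $X\times\{y\}$ and $\{x\}\times Y$. The twist of $U$ is a class in $H^2(X,\ZZ/\nu)\oplus H^2(Y,\ZZ/\nu)$. A tensor product of pullbacks of $U$ and $U^\vee$, in which the twists cancel, is an untwisted vector bundle. We normalize it by $c_1=0$, so that its Chern character is the product of the classes $\kappa$ of the factors. In particular, we get the bundles
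\[
G_{y,y'}:=U_y^\vee\otimes U_{y'}
\]
on $X$. They carry smooth hyperholomorphic metrics, with respect to the hyperk\"ahler metric of the last twistor line of the chain.

\begin{lem}
\label{lemma-KS}
The algebra $\Ext^*(U_y,U_y)$ is generated by the image of the Kodaira--Spencer map $T_yY\rightarrow\Ext^1(U_y,U_y)$.
\end{lem}

\begin{proof}
Let $K$ be the derived direct image of $U_y^\vee\otimes U$ on a ball about $y$. Its fiber at $y'$ is $R\Gamma(X,G_{y,y'})$, so it is represented near $y$ by a complex of free modules in degrees $[0,2n]$. We claim that $K\cong\OO_y[-2n]$.

Transport points of $Y$ along the horizontal sections of the twistor families. The claim holds for $U_0$, and the bundles $G_{y,y'}$ associated to $U_0$ are acyclic for $y'\neq y$. The dimensions of the cohomology groups of a hyperholomorphic bundle are constant along a twistor line \cite[Cor. 8.1]{V-bundles}. Hence, as in \cite[Theorem 2.3]{KK}, acyclicity persists along the chain, and $K$ is supported at $y$ at every point of the chain. A complex of free modules of length $2n$, with cohomology of finite length, over a regular local ring of dimension $2n$, resolves its top cohomology. This holds on every fiber of a twistor family. The top cohomology of the relative complex is therefore flat and finite over the twistor line. Its length is constant, and so equal to $1$. This proves the claim.

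The minimal free complex representing $K$ is thus the Koszul complex $\wedge^*T_yY\otimes\OO$. Its fiber at $y$ is $\Ext^*(U_y,U_y)$. The linear part of its differential is the connecting homomorphism for the first order neighborhood of $y$, which is multiplication by the Kodaira--Spencer classes.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}
\label{thm-vanishing}
Let $P\in\A(X)$ and $y_0\in Y$. For all but finitely many $y\in Y$,
\[
H^i(X,P\otimes G_{y_0,y})=H^i(X,P\otimes G_{y,y_0})=0,\qquad i\neq n.
\]
\end{thm}

\begin{proof}
Serre duality interchanges the two families and preserves $\A(X)$, so it suffices to treat $i<n$. Let $G_y$ denote either family. The locus where $H^i(P\otimes G_y)\neq 0$ is analytic, and we need only show that it is not all of $Y$, by Lemma \ref{lemma-generic}. We may assume that $P$ is simple, by Proposition \ref{prop-heart}. The case $P=\OO_x[-n]$ is clear. Otherwise, $P\otimes G_y$ restricts to the complement $X^\circ$ of a finite set $\Sigma$ as a bundle $V$ satisfying the assumptions of Section \ref{sec-hodge}, by Lemma \ref{lemma-simple}. The restriction $H^i(X,P\otimes G_y)\rightarrow H^i(X^\circ,V)$ is injective, by Lemma \ref{lemma-depth}.

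Choose $y$, such that all higher direct images of the family $P\otimes G_\bullet$ are locally free near $y$. Every class $\alpha\in H^i(X,P\otimes G_y)$ then extends to the first order neighborhood of $y$. Hence, as in \cite{GL}, the Kodaira--Spencer classes annihilate $\alpha$.

By Lemma \ref{lemma-KS}, or its transpose for the second family, there are closed $\SheafEnd(G_y)$-valued $(0,1)$-forms $\xi_a$ and $\eta_a$ on $X$, representing Kodaira--Spencer classes, such that
\[
\bs_c\cdot{\rm id}=\sum_a\xi_a\eta_a+\db\tau .
\]
We may choose the $\xi_a$ to vanish near $\Sigma$, by the Dolbeault Lemma. Then $\tau$ is closed near $\Sigma$, and we may choose it to vanish there as well. Let $u$ represent the restriction of $\alpha$ to $X^\circ$ and write $\eta_au=\db v_a$. Then $\bs_cu=\db(\tau u-\sum_a\xi_av_a)$, and the form in parentheses has compact support in $X^\circ$. Hence $\alpha=0$, by Corollary \ref{cor-lefschetz}.
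\end{proof}

\section{Positivity of the Chern character}
\label{sec-positivity}
We prove Theorem \ref{thm-positivity} in this section. We begin with a lemma of linear algebra. It is an abstract version of the semi-positivity of $i\alpha\wedge\bar{\alpha}$, for a holomorphic one-form $\alpha$.

\subsection{Polarized Lefschetz modules}
Let $M=\bigoplus_{i=0}^{2m}M^i$ be a finite dimensional graded vector space. Let $Q$ be a non-degenerate sesquilinear form pairing $M^i$ with $M^{2m-i}$. We say that an operator $L$ of degree $2$ {\em polarizes} $M$, if $L$ is $Q$-skew, $L^{m-i}:M^i\rightarrow M^{2m-i}$ is bijective for $i\leq m$, and
\[
h_L(u,v):=Q(u,w_Lv)
\]
is Hermitian and positive definite. Here $w_L$ is the Weyl element of the $\mathfrak{sl}_2$-triple determined by $L$ and the grading.

\begin{lem}
\label{lemma-nef}
Assume that $L$ polarizes $M$. Let $a_1,b_1,\dots,a_k,b_k$, $k\leq m$, be operators of degree one and square zero, which anticommute with each other and commute with $L$. Assume that
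\[
Q(a_ju,v)=-Q(u,b_jv),\qquad Q(b_ju,v)=Q(u,a_jv).
\]
Then $Q(u,\,a_1b_1\cdots a_kb_kL^{m-k}u)\geq 0$, for all $u\in M^0$.
\end{lem}

\begin{proof}
Set $a:=a_1$ and $b:=b_1$. We show first that $L+t\,ab$ polarizes $M$, for $t\geq 0$. The adjoints with respect to $h_L$ are $L^*=\Lambda$, $a^*=-[\Lambda,b]$, and $b^*=[\Lambda,a]$, by (\ref{eq-weyl}). Taking commutators of $\Lambda$ with $a^2$, $b^2$, and $\{a,b\}$, we get
\[
\{a,b^*\}=\{b,a^*\}=0,\qquad \{a,a^*\}=\{b,b^*\}=:\Delta .
\]
Furthermore, $[a^*,L]=b$ and $[b^*,L]=-a$. The non-negative operator $\Delta$ thus commutes with $a$, $b$, $a^*$, $b^*$, and $L$. On its kernel $a=b=0$. On the eigenspace of an eigenvalue $\lambda>0$, set $D:=(aa^*+bb^*)/\lambda$. Then $[D,ab]=2ab$ and $[D,L]=2ab/\lambda$, so that
\[
e^{sD}Le^{-sD}=L+\frac{e^{2s}-1}{\lambda}\,ab .
\]
Hence, $L+t\,ab$ is conjugate to $L$ by a graded automorphism, for every $t\geq 0$, and it has the Lefschetz property.

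The operator $L+t\,ab$ is $Q$-skew, and so its Weyl element preserves $Q$. The square of that element is $(-1)^{i-m}$ on $M^i$. Consequently, $h_{L+tab}$ is Hermitian, if and only if $Q(u,v)=(-1)^{i-m}\overline{Q(v,u)}$ for $u\in M^i$. This condition is independent of $t$ and holds for $t=0$. The Hermitian forms $h_{L+tab}$ are non-degenerate and depend continuously on $t$, so they are all positive definite.

Repeating the argument, we find that $L_t:=L+t\sum_ja_jb_j$ polarizes $M$. Thus $Q(u,L_t^mu)=m!\,h_{L_t}(u,u)\geq 0$, for $u\in M^0$ and $t\geq 0$. This is a polynomial in $t$ of degree at most $k$. Its coefficient of $t^k$ is $m!/(m-k)!$ times the number in the statement.
\end{proof}

\subsection{Sheaves on the cartesian square}
Give both factors of $Y\times Y$ the same hyperk\"ahler structure. For $\E\in D(Y\times Y)$, let $m_k(\E)\,\bs^k\otimes\sigma^k$ be the component of $\ch(\E)$ in the line $H^{0,2k}(Y)\otimes H^{2k,0}(Y)$.

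\begin{prop}
\label{prop-square}
Let $\E$ be a coherent sheaf on $Y\times Y$ and let $0\leq k<n$. Then $(-1)^km_k(\E)\geq 0$. If $\E$ is a torsion sheaf, then $m_k(\E)=0$.
\end{prop}

\begin{proof}
A torsion sheaf is supported in codimension at least $2n>2k$, so its class $\ch_{2k}$ vanishes. As $m_k$ is additive, we may assume that $\E$ is reflexive and has no subsheaf of intermediate rank. It then carries an admissible hyperholomorphic metric, by Lemma \ref{lemma-generic}. Let $\Theta$ be its curvature. For almost every $y$, the slice $Y\times\{y\}$ meets the singular locus of $\E$ in a finite set, and $\Theta$ is square integrable on the slice. Fix such a point $y$. Let $E$ be the restriction of $\E$ to the complement $Y^\circ$ of that finite set in the slice. We apply Section \ref{sec-hodge} to $V:=\SheafEnd(E)$.

Step 1: Let $\Z$ be the space of smooth $V$-valued forms on $Y^\circ$ annihilated by $\db$ and $\delta$. Let $M$ be its quotient by the radical of $Q$. The $\db$-exact elements of $\Z$ lie in the radical. Hence, $\Harm^i\rightarrow M^i$ is surjective for $i\leq n-1$, by Theorem \ref{thm-hodge}, and it is injective, by Lemma \ref{lemma-HR}. The space $M^{2n-2-i}$ is dual to $M^i$, so it is the isomorphic image of $L^{n-1-i}\Harm^i$. It follows that $\Harm$ maps onto $M$ and, by Lemma \ref{lemma-HR}, that $M=\Harm/\ker(L)$.

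The operator $L$ thus has the Lefschetz property on $M$, with $m=n-1$. The Weyl element of $M$ takes $v$ to $\tilde{v}$, in the notation of Lemma \ref{lemma-HR}. That lemma shows that $L$ polarizes $M$.

Step 2: Let $f_1,\dots,f_{2n}$ be a unitary frame at $y$ of the second factor, with $Jf_a=s_{ab}\bar{f}_b$. Define $V$-valued forms on $Y^\circ$ by $\xi_a:=\Theta(f_a,\bar{e}_c)\bar{e}^c$. Extend the $f_a$ to holomorphic coordinate vector fields. Then $\xi_a=[\nabla_{f_a},\db]$, where $\db$ is taken along the first factor. Differentiating the equality $\db^2=0$ once and then twice, we find that $\db\xi_a=0$ and that $\xi_a\xi_b+\xi_b\xi_a$ is $\db$-exact on $Y^\circ$.

The form $\Theta$ is $J$-invariant and skew-Hermitian. Hence,
\[
\Theta(f_{2j},\bar{e}_d)=-s_{dc}\Theta(\bar{f}_{2j-1},e_c)=-s_{cd}\Theta(f_{2j-1},\bar{e}_c)^*,
\]
that is, $\xi_{2j}=-\xi_{2j-1}'$. Let $a_j$ and $b_j$ be left multiplication by $\xi_{2j-1}$ and by $-\xi_{2j}$. They satisfy the two adjunction formulas of Lemma \ref{lemma-nef}, by (\ref{eq-adjoint}). They anticommute with $\db$ and so, by adjunction, with $\delta$. They therefore act on $\Z$ and on $M$. Their anticommutators take $\Z$ to $\db$-exact forms, and so vanish on $M$.

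Step 3: Set $\zeta:=\prod_{j=1}^k(-\xi_{2j-1}\xi_{2j})$. Lemma \ref{lemma-nef}, applied with $u={\rm id}_E$, yields
\begin{equation}
\label{eq-trace}
\int_{Y^\circ}\tr(\zeta)\,\bs_c\,\bs^{n-1-k}\sigma^n\geq 0 .
\end{equation}
Where $\E$ is locally free, the Dolbeault class of $\ch_{2k}(\E)$ is represented by $\tr\left((i\Theta/2\pi)^{2k}\right)/(2k)!$. Evaluate this form on $f_1,\dots,f_{2k}$ and restrict to the slice. Only the summand $f^a\wedge\xi_a$ of $\Theta$ contributes. The $\xi_a$ anticommute in cohomology, and we get the equality
\[
(-1)^k(2\pi)^{-2k}\,\tr(\zeta)=k!\,m_k(\E)\,\bs^k
\]
in $H^{2k}(Y^\circ,\OO)$. The integral (\ref{eq-trace}) depends only on this class, and $\int\bs_c\bs^{n-1}\sigma^n=\int_Y(\sigma\bs)^n$ is positive. The inequality follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-positivity}}
The first assertion is Proposition \ref{prop-heart}. Let $P$ be a non-zero object of $\A(X)$. The number $d_n(P)$ is a positive multiple of the rank. If the rank vanishes, then $P=T[-n]$ and $d_0(P)$ is the length of $T$. It remains to show that $d_k(P)\geq 0$, for $k<n$.

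Fix $x\in X$. Denote by $\pi_i$ and $\pi_{ij}$ the projections from $X\times Y\times Y$ and set
\[
W:=\pi_{12}^*U^\vee\otimes\pi_{13}^*U\otimes\pi_2^*U_x\otimes\pi_3^*U_x^\vee,
\qquad
\K:=R\pi_{23,*}(\pi_1^*P\otimes W)[n].
\]
The bundle $W$ is untwisted and restricts to $X\times\{(y,y')\}$ as a direct sum of copies of $G_{y,y'}$. The sheaves $\HH^i(\K)$, $i\neq 0$, are thus torsion, by Theorem \ref{thm-vanishing}. Hence, $(-1)^km_k(\K)\geq 0$, by Proposition \ref{prop-square}.

The component of $\kappa(U)\sqrt{\td_{X\times Y}}$ in $H^*(X)\otimes H^{2k,0}(Y)$ is $\mu_k\,\bs_X^k\otimes\sigma_Y^k$, with $\mu_k\neq 0$, by Theorem \ref{thm-markman}(2). The classes $\td_Y$ and $\kappa(U_x)$ are sums of classes of type $(p,p)$, so they affect such components only through their terms of degree zero. The corresponding component of $\kappa(U)$ is therefore $\mu_k\bs_X^k\td_X^{-1/2}\otimes\sigma_Y^k$. The component of $\kappa(U^\vee)$ in $H^*(X)\otimes H^{0,2k}(Y)$ is its complex conjugate. The Grothendieck--Riemann--Roch Theorem now yields
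\[
m_k(\K)=(-1)^n\nu^2|\mu_k|^2\int_X\ch(P)(\sigma_X\bs_X)^k .
\]
Take $\lambda$ to be a multiple of $\sigma_X+\bs_X$ in (\ref{eq-d}). As $q(\sigma_X+\bs_X)>0$, we see that $d_k(P)$ is a positive multiple of $(-1)^km_k(\K)$.
\qed

\section{Construction of the stability conditions}
\label{sec-proof}
We first compare $\Gamma$ with $N(X)$. We then show that the classes of the objects of $\A(X)$ lie in a strictly convex cone in $N(X)_\RR$, and deduce Theorem \ref{thm-main}.

\subsection{The numerical Grothendieck group}
Let $C(X)\subset H^*(X,\QQ)$ be the span of the Chern characters of the objects of $D(X)$. It is a subring.

\begin{lem}
\label{lemma-numerical}
A class $v$ vanishes in $N(X)$, if and only if $\int_X\ch(v)\gamma=0$ for all $\gamma\in C(X)$. The functions $d_j$ factor through $N(X)$.
\end{lem}

\begin{proof}
$C(X)$ contains the class of a point. A coherent sheaf $F$ is locally free away from a finite set, and so $\ch({\rm Sym}^2F)-\ch(\wedge^2F)$ equals $\sum_k2^k\ch_k(F)$ modulo the class of a point. Hence, $C(X)$ is a graded subring. In particular, it contains $\td_X$ and its inverse. The first assertion follows by Riemann--Roch.

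Let $q^{-1}\in H^4(X,\QQ)$ be the image of the dual form in ${\rm Sym}^2H^2(X,\QQ)$. Markman proved that $q^{-1}$ is a linear combination of $c_2(TX)$ and $\ch_2(\SheafEnd(E))$, for a twisted reflexive sheaf $E$ on $X$ \cite{markman-BBF}. Thus $q^{-1}\in C(X)$. Contracting the term of degree $2j$ in (\ref{eq-d}) with the $j$-th power of the dual form, we find that $d_j$ is a constant multiple of $\int_X(q^{-1})^j\,\ch$.
\end{proof}

\begin{prop}
\label{prop-cone}
There exist classes $\gamma_1,\dots,\gamma_s$ spanning $C(X)$, such that $(-1)^n\int_X\ch(P)\gamma_j\geq 0$, for all $j$ and all $P\in\A(X)$.
\end{prop}

\begin{proof}
Fix $y_0\in Y$. Given $P'\in\A(Y)$ and $x\in X$, set
\[
F_x(P'):=R\pi_{X,*}\left(\pi_Y^*P'\otimes U\otimes\pi_Y^*U_x^\vee\otimes\pi_X^*U_{y_0}^\vee\right)[n].
\]
Its fiber at $x'$ is a direct sum of copies of $R\Gamma(Y,P'\otimes U_x^\vee\otimes U_{x'})[n]$. The latter has no cohomology in degrees less than $-n$, since $P'$ has none in negative degrees. It has none in degrees greater than $n$, by Serre duality. Apply Theorem \ref{thm-vanishing} with the roles of $X$ and $Y$ reversed. Fixing $x$ and varying $x'$, we find that $F_x(P')$ belongs to $\A(X)$. Fixing $x'$ and varying $x$, we find that $F_x(P')$ is a vector bundle near $x'$, for all but finitely many $x$.

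The class $\gamma(P'):=\ch(F_x(P'))$ is independent of $x$. Given $P\in\A(X)$, choose $x$ so that $F_x(P')$ is a vector bundle near each of the finitely many points where $P$ is not. Then $P\otimes F_x(P')$ belongs to $\A(X)$, and Theorem \ref{thm-positivity} yields
\[
(-1)^n\int_X\ch(P)\gamma(P')=d_0(P\otimes F_x(P'))\geq 0 .
\]

The assignment $\ch(P')\mapsto\gamma(P')$ is the restriction of a linear isomorphism $H^*(Y,\QQ)\rightarrow H^*(X,\QQ)$, by Theorem \ref{thm-markman}(2) and Grothendieck--Riemann--Roch. It embeds $C(Y)$ in $C(X)$. The two spaces have the same dimension, by symmetry. Hence, the classes $\gamma(P')$, $P'\in\A(Y)$, span $C(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Set $\gamma:=\gamma_1+\cdots+\gamma_s$. The formula $\|v\|:=\sum_j|\int_X\ch(v)\gamma_j|$ defines a norm on $N(X)_\RR$, by Lemma \ref{lemma-numerical}. For $\epsilon\geq 0$, set $Z_\epsilon:=-\int_X(e^{-B-i\omega}+\epsilon\gamma)\ch$. It factors through $N(X)$, and $Z_0=Z_{B,\omega}$ factors through $\Gamma$. Equation (\ref{eq-d}) and Proposition \ref{prop-cone} yield
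\[
Z_\epsilon(P[n])=-\sum_{j=0}^nd_j(P)z^j-\epsilon\|P\|,\qquad P\in\A(X).
\]
Set $\vartheta:=\frac{n}{2}\arg z$, so that $|\vartheta|<\pi/2$, and set $Z'_\epsilon:=-ie^{-i\vartheta}Z_\epsilon$. The argument of $e^{-i\vartheta}z^j$ has absolute value at most $|\vartheta|$, for $0\leq j\leq n$. Theorem \ref{thm-positivity} thus yields
\begin{equation}
\label{eq-support}
{\rm Im}\,Z'_\epsilon(P[n])\ \geq\ \cos(\vartheta)\Big(\sum_{j=0}^n|d_j(P)|\,|z|^j+\epsilon\|P\|\Big)\ >\ 0,
\end{equation}
for every non-zero $P\in\A(X)$.

We conclude that $Z'_\epsilon$ is a stability function on the heart $\A(X)[n]$. Harder--Narasimhan filtrations exist, since the heart has finite length \cite[Prop. 2.4]{bridgeland}. Inequality (\ref{eq-support}) is the support property with respect to $\Gamma$, if $\epsilon=0$, and with respect to $N(X)$, if $\epsilon>0$. Simple objects of the heart are stable. So the skyscraper sheaves and the slope-stable vector bundles are stable, by Lemma \ref{lemma-simple}.

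The skyscraper sheaves have phase $\frac{1}{2}-\frac{\vartheta}{\pi}$. Rotate the stability condition, adding $\frac{1}{2}+\frac{\vartheta}{\pi}$ to all phases \cite[Lemma 8.2]{bridgeland}. The central charge becomes $Z_\epsilon$ and the phase of the skyscraper sheaves becomes $1$.

Finally, let $n=2$. Then $H^4(X,\QQ)={\rm Sym}^2H^2(X,\QQ)$, and the $\mathfrak{so}(q)$-invariant classes are spanned by $1$, $q^{-1}$, and the class of a point. The numbers $d_0,d_1,d_2$ determine the Chern character, and so $\Gamma=N(X)$.
\qed

\end{document}
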